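\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Nz}{\mathbb N}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Cz}{\mathbb C}
\newcommand{\Az}{\mathbb A}
\newcommand{\Pz}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{Weierstrass semigroups and Murphy's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a non-empty affine scheme of finite type over $\Zz$. We construct a symmetric numerical semigroup $H$ such that the moduli stack of pointed curves with Weierstrass semigroup $H$ maps smoothly onto $X$, with geometrically irreducible fibres.
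\end{abstract}
\maketitle

\section{Introduction}

Let $P$ be a rational point on a smooth projective curve $C$ of genus $g$. The pole orders at $P$ of the regular functions on $C\setminus P$ form a subsemigroup $H$ of $\Nz=\{0,1,\ldots\}$ which misses exactly $g$ numbers. It is called the Weierstrass semigroup of $P$. Conversely, any numerical semigroup $H$ (a submonoid of $\Nz$ with finite complement) defines a locally closed substack $\cM^H$ of the moduli stack $\cM_{g,1}$ over $\Zz$. The question of Hurwitz \cite{Hu}, which semigroups occur on a curve, asks when $\cM^H$ is non-empty. By the work of Pinkham \cite{Pi}, $\cM^H$ also describes the negatively graded smoothings of the monomial curve with semigroup $H$.

The purpose of this article is to show that the spaces $\cM^H$ are as complicated as arbitrary schemes. For every non-empty affine scheme $X$ of finite type over $\Zz$ we find a semigroup $H$ and a smooth surjective morphism $\cM^H\to X$ with geometrically irreducible fibres, which is onto on the points with values in any infinite field (Theorem \ref{main}). The semigroup can be taken symmetric, so that $(2g-2)P$ is a canonical divisor. Thus the $\cM^H$ satisfy Murphy's law in the sense of Vakil \cite{Va}: up to smooth morphisms, they have every singularity of finite type over $\Zz$. The theorem also bears on the question of Hurwitz. It determines the sets of characteristics in which a semigroup can be a Weierstrass semigroup. For instance, for each prime $p$ there is one which occurs only in characteristic $p$, and another which occurs in every characteristic except $p$.

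The first semigroup with $\cM^H$ empty was found by Buchweitz \cite{Bu}. Further examples, among them symmetric ones, were obtained from double covers by St\"ohr and Torres \cite{To} and by Komeda \cite{Ko}. Over $\Cz$, Eisenbud and Harris \cite{EH} constructed components of the expected dimension for semigroups of small weight, Bullock \cite{Bl} proved irreducibility for $g\le 6$, and Pflueger \cite{Pf} showed that $\cM^H$ can be reducible. As far as we know, it has remained open whether Murphy's law holds for these spaces. Vakil proves it for curves with a linear series. That does not cover our situation, where the divisor is concentrated in one point and the linear series of all its multiples have prescribed dimension.

As in \cite{Va}, and as in Cartwright's work on tropical divisors \cite{Ca}, the scheme $X$ enters through Mn\"ev's theorem on configurations of points in the plane \cite{Mn}. We use it in the form given by Lafforgue \cite{La}. The difficulty is to record a configuration of $N$ points in the semigroup of a single point. We lift the configuration to points $p_1,\ldots,p_N$ on a complete intersection curve, and build a tower of $N$ double covers from the line bundles $\cO(p_i)$. The semigroup at the top of the tower then contains, in its $2^N$ residue classes modulo $2^N$, information on each of the $2^N$ subsets of the configuration. The idea of recognizing a double cover from the semigroup of a ramification point is taken from \cite{To}. We need it for families, for line bundles on the cover, and in all characteristics.

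The semigroups that we obtain are very large, and their multiplicity grows with $X$. We do not know how much of the result survives if the multiplicity is bounded.

\section{Pointed curves and double covers}

The first three lemmas of this section are standard over a field. We give proofs because we need them over an arbitrary base. All base rings and schemes are Noetherian. A \emph{pointed curve} $(C,P)$ over $S$ is a smooth proper morphism $f:C\to S$ with geometrically connected fibres of dimension one, together with a section $P$. We write $g$ for the genus and $\omega$ for the relative canonical bundle.

\begin{definition}
Let $E\subset\Zz$ be bounded below and contain all large integers. A line bundle $L$ on $C$ has \emph{type} $E$ if, for each $m\in\Zz$, the sheaf $R^1f_*L(mP)$ is locally free of rank $\#\{e>m\mid e\notin E\}$. We say that $(C,P)$ has type $H$ if $\cO_C$ has type $H$. The stack of pointed curves of type $H$ is denoted by $\cM^H$.
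\end{definition}

Over a field every $L$ has a type, namely the set of pole orders at $P$ of its non-zero sections on $C\setminus P$. In general, having type $E$ is a locally closed condition on $S$, given by Fitting ideals and compatible with base change. In particular $\cM^H$ is of finite type over $\Zz$. If $L$ has type $E$, then $f_*L(mP)$ is locally free of rank $\#\{e\le m\mid e\in E\}$ and commutes with base change. If moreover $E\subset\Nz$, then Riemann--Roch for $L(-P)$ gives
\begin{equation}\label{deg}
\deg L=g-g(E),\qquad\text{where }g(E)=\#(\Nz\setminus E).
\end{equation}

For $S=\Spec A$ we filter $\Gamma(L)=H^0(C\setminus P,L)$ by the submodules $\Gamma(L)_m=H^0(L(mP))$. After shrinking $S$ we may trivialize the restrictions of $\cO(P)$ and $L$ to $P$. Taking leading terms then embeds $\gr\Gamma(L)$ into $A[t,t^{-1}]$. We write $A[E]$ for the span of the $t^e$, $e\in E$.

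\begin{lemma}\label{type}
\begin{enumerate}
\item In this situation, $L$ has type $E$ if and only if $\gr\Gamma(L)=A[E]$.
\item For any $F\in\Zz$, the bundle $L$ has type $E$ if and only if $\omega\otimes L^{-1}((1-F)P)$ has type $\{e\mid F-e\notin E\}$.
\item If $(C,P)$ has type $H$, then $L$ has type $H$ if and only if it is trivial locally on $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Consider the exact sequence
$$0\to\gr_m\Gamma(L)\to A\to H^1(L((m-1)P))\to H^1(L(mP))\to0 .$$
If $L$ has type $E$, the kernel of the last map is projective, of rank $0$ for $m\in E$ and of rank $1$ otherwise. Hence $\gr_m\Gamma(L)$ is $A$ in the first case and $0$ in the second. The converse follows from the same sequence by descending induction on $m$.

(2) Locally $Rf_*L(mP)$ is represented by a matrix, and by duality $Rf_*(\omega\otimes L^{-1}(-mP))$ is represented by its transpose. The cokernel of a matrix is locally free if and only if that of the transpose is. The ranks are found on the fibres by Serre duality.

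(3) If $L$ has type $H$, it has degree $0$, and a local generator of $f_*L$ is non-zero on each fibre. This section vanishes nowhere. The converse is clear.
\end{proof}

All filtrations below are increasing, exhaustive and zero in negative degrees. The next construction is Pinkham's \cite{Pi}.

\begin{lemma}\label{proj}
Let $H$ be a numerical semigroup and $R$ a filtered $A$-algebra with $\gr R\cong A[H]$. Then $C=\Proj\bigoplus_m R_m$ is flat and projective over $A$, and its geometric fibres are integral curves. It has a section $P$, along which it is smooth, with
$$C\setminus P=\Spec R,\qquad \cO_C(1)=\cO(P),\qquad R_m=H^0(\cO(mP)).$$
Locally on the base, every pointed curve of type $H$ arises in this way from $R=\Gamma(\cO_C)$.
\end{lemma}
\begin{proof}
The $R_m$ are free over $A$, and the construction commutes with base change. Let $w$ be the element $1$, placed in degree one. The quotient of $\bigoplus R_m$ by $w$ is $A[H]$. Hence $\bigoplus R_m$ is finitely generated, and it is a two-dimensional domain if $A$ is a field. Also $D_+(w)=\Spec R$.

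Take $c>0$ with $c,c+1\in H$, and lift $t^c,t^{c+1}$ to homogeneous elements $u,v$. The open set $D_+(uv)$ contains $P=V(w)$, and on it $v/u$ is a unit of degree one. There $P$ is defined by the non-zero divisor $z=wu/v$, and its coordinate ring is $A[t,t^{-1}]_0=A$. So $P$ is a section, $C$ is smooth along $P$, and $\cO_C(1)=\cO(P)$. For $h\in R_m$ the function $z^mh$ is regular near $P$, and its restriction to $P$ is the class of $h$ in $\gr_mR\subset A$. Thus the filtration is the one by pole order. The last assertion follows from Lemma \ref{type}(1) and the ampleness of $P$.
\end{proof}

\begin{lemma}\label{lift}
Let $W'$ be a filtered module over a filtered ring $B$, and let $G\subset\gr W'$ be a graded $\gr B$-submodule. Assume that $G$ has a presentation with generators and relations in degrees $\le d$, and that $G$ agrees with $\gr W'$ in these degrees. Then any lifts of the generators to $W'$ generate the submodule $W=BW'_d$, and $\gr W=G$ for the induced filtration.
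\end{lemma}
\begin{proof}
The lifts define a map $\psi:\Phi\to W'$ from a filtered free module, such that $\gr\psi$ has image $G$. By induction, $\psi(\Phi_m)=W'_m$ for $m\le d$. Hence $\psi(\Phi)=W$. A defining relation of degree $m$ lifts to an element of $\Phi_m$ with image in $W'_{m-1}$. After a correction by an element of $\Phi_{m-1}$, the lift lies in $\ker\psi$. Therefore every homogeneous element of $\ker\gr\psi$ lifts to $\ker\psi$. Now let $0\neq x\in W$ and choose a preimage of minimal degree. Its leading form is not in $\ker\gr\psi$, so it is mapped to the leading form of $x$. The latter thus lies in $G$.
\end{proof}

We turn to double covers. For an odd number $b=2\beta-1>0$ and cofinite sets $E_1,E_2\subset\Nz$ put
$$D_b(E_1,E_2)=\{2e\mid e\in E_1\}\cup\{2e+b\mid e\in E_2\}.$$
For a semigroup and an ideal this is the numerical duplication of \cite{DS}. We have
\begin{equation}\label{gaps}
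g(D_b(E_1,E_2))=g(E_1)+g(E_2)+\beta-1 .
\end{equation}
Given $(C,P)$ and $L$, let $J=L(-\beta P)$. A pair of sections
$$\alpha\in H^0(J^{-1}(-P)),\qquad\gamma\in H^0(J^{-2}(-P))$$
makes $\cO_C\oplus J$ into an algebra, with $y^2=\alpha y+\gamma$ in terms of a local generator $y$ of $J$. Its spectrum is a double cover $\pi:C'\to C$, and $y=0$ defines a section $P'$ above $P$. We call the pair \emph{admissible} if $C'$ is smooth over $S$. In this case we call $(C',P')$ a \emph{$b$-cover} of $(C,P,L)$.

\begin{lemma}\label{cover}
\begin{enumerate}
\item A $b$-cover is a pointed curve. For a line bundle $M$ on $C$, the bundle $\pi^*M$ has type $D_b(E_1,E_2)$ if and only if $M$ has type $E_1$ and $M\otimes L$ has type $E_2$.
\item If $\beta-\deg L\ge2g+2$, the admissible pairs form an open subscheme of a vector bundle over $S$ which meets every fibre.
\end{enumerate}
\end{lemma}
\begin{proof}
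(1) The geometric fibres of $C'$ are connected, since they have only one point above $P$. If $z$ is a local equation of $P$, then $C'$ is given by $y^2=z(\alpha_1y+\gamma_1)$, and smoothness forces $\gamma_1$ to be a unit along $P$. Hence $\pi^*P=2P'$. Since $\pi_*\cO(-P')=\cO(-P)\oplus J$, the projection formula gives
\begin{equation}\label{split}
\pi_*\big(\pi^*M(mP')\big)=M\big(\lfloor m/2\rfloor P\big)\oplus(M\otimes L)\big(\lfloor (m-b)/2\rfloor P\big)
\end{equation}
for all $m$. A direct sum of coherent sheaves on $S$ is locally free if and only if both summands are. On a fibre, the two summands in \eqref{split} supply the even and the odd pole orders. This proves the claim.

(2) The bundles $J^{-1}(-P)$ and $J^{-2}(-P)$ are very ample and non-special on the fibres. So the pairs form a vector bundle, and admissibility is an open condition. It remains to find an admissible pair over an algebraically closed field. By Bertini's theorem, $J^{-1}$ and $J^{-2}$ have sections whose zeros are simple and include $P$. If the characteristic is not $2$, take such a section for $\gamma$ and put $\alpha=0$. In characteristic $2$ take such a section for $\alpha$ and put $\gamma=\alpha s$, where $s\in H^0(J^{-1})$ has no zero in common with $\alpha$. A singular point would then satisfy $\alpha=y=0$. But there the differential of $y^2-\alpha y-\alpha s$ is $s\,d\alpha\neq0$.
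\end{proof}

\begin{lemma}\label{down}
Let $H$ be a numerical semigroup, $E\subset\Nz$ cofinite, and $b$ odd and sufficiently large in terms of $H$ and $E$. Then every pointed curve $(C',P')$ of type $D_b(H,E)$ over $S$ determines a pointed curve $(C,P)$ of type $H$, a line bundle $L$ of type $E$ on $C$, and a morphism $\pi:C'\to C$ which over each affine open subset of $S$ is a $b$-cover of $(C,P,L)$.

The construction is compatible with isomorphisms and base change. Applied to a $b$-cover of a triple $(C,P,L)$ of these types, it returns that triple.
\end{lemma}
\begin{proof}
Choose $d$ such that the ring $\Zz[2H]$ has generators and relations in degrees $\le d$, and let $b>d$. We first work locally on $S$. Let $R'=\Gamma(\cO_{C'})$ and let $R\subset R'$ be the subalgebra generated by $R'_d$. Let a weighted polynomial ring $B$ over $A$ act on $R'$ through lifts of the generators of $A[2H]$. Lemma \ref{lift}, applied to the cyclic module $G=A[2H]$, shows that $R=B\cdot1$ and
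$$\gr R=A[2H].$$
As this is an $A$-module direct summand of $\gr R'$, the formation of $R$ commutes with base change. We put $R_m=R\cap R'_{2m}$ and obtain $(C,P)$ from Lemma \ref{proj}. The extension $\bigoplus R_m\subset\bigoplus R'_{2m}$ is finite, since it is finite modulo $w$. It defines a finite morphism $\pi:C'\to C$ with $\pi^*P=2P'$. The filtered algebra $R$ does not depend on the trivializations or lifts, so these data glue over $S$.

To see that $C$ is smooth we may assume that $A$ is an algebraically closed field. A non-zero element of $R'\cap\operatorname{Frac}R$ has even pole order at $P'$. This order then lies in $2H$, and can be lowered by subtracting an element of $R$. By induction $R=R'\cap\operatorname{Frac}R$, so that $R$ is normal.

It follows, over any $S$, that $\pi$ is flat of degree $2$. Put $J=\pi_*\cO_{C'}/\cO_C$ and $L=J(\beta P)$. If $g'$ is the genus of $C'$, then $\deg J=2g-1-g'$, and $g'\ge\beta-1$ by \eqref{gaps}. For large $b$ and affine $S$ we therefore have $H^1(J^{-1}(-P))=0$, and the sequence
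$$0\to\cO(-P)\to\pi_*\cO(-P')\to J\to0$$
splits. We obtain $\pi_*\cO_{C'}=\cO_C\oplus J$, where a local generator $y$ of $J$ vanishes on $P'$. Then $y^2=\alpha y+\gamma$ vanishes on $2P'=\pi^*P$, which means that $\alpha$ and $\gamma$ vanish on $P$. So $\pi$ is a $b$-cover, and $L$ has type $E$ by Lemma \ref{cover}(1).

Finally, if $C'$ is given as a $b$-cover of $(C,P,L)$, then $R'_d=\Gamma(\cO_C)_{\lfloor d/2\rfloor}$ by \eqref{split}. Hence $R=\Gamma(\cO_C)$.
\end{proof}

\begin{lemma}\label{downL}
In the situation of Lemma \ref{down}, let $E_1,E_2\subset\Nz$ be cofinite sets with
$$E_1+H\subset E_1,\qquad g(E_1)+g(E)=g(E_2)+g(H),$$
and let $b$ be sufficiently large also in terms of $E_1$. Then every line bundle $M'$ of type $D_b(E_1,E_2)$ on $C'$ determines a line bundle $M$ on $C$ with $\pi^*M\cong M'$. The construction is compatible with isomorphisms and base change, and applied to a pull-back $\pi^*M$ it returns $M$.
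\end{lemma}
\begin{proof}
Enlarge $d$ so that the $\Zz[2H]$-module $\Zz[2E_1]$ is presented in degrees $\le d$, and let $b>d$. Locally on $S$ put $W=R\cdot\Gamma(M')_d$. By Lemma \ref{lift} we have $\gr W=A[2E_1]$, a direct summand of the $A$-module $\gr\Gamma(M')$. The graded module $\bigoplus W_{2m}$ therefore defines a coherent subsheaf $M\subset\pi_*M'$ which is flat over $S$ and remains a subsheaf after any base change. These subsheaves glue.

On a geometric fibre, $M$ is torsion free, and $\chi(M(mP))=m+1-g(E_1)$ for large $m$. So there it is invertible of degree $g(H)-g(E_1)$. By flatness $M$ is invertible on $C$. By \eqref{deg}, \eqref{gaps} and our hypothesis,
$$\deg M'=g(H)+g(E)-g(E_1)-g(E_2)=2\deg M .$$
The map $\pi^*M\to M'$ is non-zero on each fibre, and hence an isomorphism. The last assertion follows from \eqref{split} as before.
\end{proof}

\section{The moduli space for the semigroup of a configuration}

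We fix a non-empty affine scheme $X$ of finite type over $\Zz$. Call a morphism \emph{elementary} if it is a finite composition of morphisms $V\to S$, where $V$ is an open subscheme of a vector bundle over $S$ and meets every fibre. An elementary morphism is smooth and surjective, has geometrically irreducible fibres, and is onto on $k$-points for every infinite field $k$.

Let $\Lambda$ be a simple matroid of rank $3$ on $\{1,\ldots,N\}$, with rank function $\rk$, in which any three of $1,2,3,4$ are independent. Let $\Conf(\Lambda)\subset(\Pz^2_\Zz)^N$ be the subscheme on which the determinant of three points is zero for each dependent triple and invertible for each independent triple. Then $\Conf(\Lambda)=PGL_3\times U(\Lambda)$, where $U(\Lambda)$ consists of the configurations that begin with the standard projective frame. The theorem of Mn\"ev, in the version of \cite[Th\'eor\`eme I.14]{La} (see also \cite{LV}), states:

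\smallskip
\emph{There is a matroid $\Lambda$ as above such that $U(\Lambda)$ is isomorphic to an open subscheme of some $X\times\Az^l$ which projects onto $X$.}
\smallskip

\noindent We need a small addition to it.

\begin{lemma}\label{sep}
There is a matroid $\Lambda$ with an elementary morphism $U(\Lambda)\to X$, such that for any $i\neq j$ there is a set $T$, containing neither of them, with $\rk(T\cup\{i\})\neq\rk(T\cup\{j\})$.
\end{lemma}
\begin{proof}
Call a line long if it contains at least three points of the configuration. It suffices that any two points be separated by a long line, containing one of them but not the other. Indeed, we can then take for $T$ two further points on that line.

Enlarge a configuration $p_1,\ldots,p_N$ by a point $o$ that lies on no line $p_ip_j$. Then add, for each $j$ in turn, a point $o_j$ of the line $op_j$ that lies on no other line through two earlier points. Each addition gives an elementary morphism between the schemes $U$. In fact $o$ moves in an open subset of the affine plane $\Pz^2\setminus p_1p_2$, and $o_j$ in an open subset of $op_j\setminus o$, which is a line bundle with zero section $p_j$.

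Afterwards every point lies on a long line. Repeat the whole procedure once. Now every point other than the new $o_j$ lies on two long lines, and so is separated from all other points. Two of the new points $o_i,o_j$ are separated by the line $oo_j$.
\end{proof}

We fix such a $\Lambda$ and put $n=N-1$. The next step is to lift the configurations from the plane to $\Az^n$. For $T\subset\{1,\ldots,N\}$ define
$$r_d(T)=\begin{cases}\min(d,\rk T)&0\le d\le3,\\ \min(\rk T+d-3,\#T)&3\le d\le N.\end{cases}$$
This increases with $d$ in steps of $0$ or $1$. Since $\#T-\rk T\le N-3$, we have $r_N(T)=\#T$. We say that a matrix over a ring has rank $r$ if its minors of size $r+1$ vanish and those of size $r$ generate the unit ideal. Equivalently, its cokernel is locally free of the corresponding rank.

Let $Y$ be the scheme of $N\times N$-matrices with first row $(1,\ldots,1)$ such that, for all $d$ and $T$, the submatrix formed by the first $d$ rows and the columns in $T$ has rank $r_d(T)$. These matrices are invertible. We regard their columns as points $p_1,\ldots,p_N$ of $\Az^n$. The first three rows define a point of $\Conf(\Lambda)$, and so a morphism $Y\to U(\Lambda)\to X$.

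\begin{lemma}\label{Y}
The morphism $Y\to X$ is elementary.
\end{lemma}
\begin{proof}
The conditions with $d\le3$ say that the first three rows form a point of $\Conf(\Lambda)$ which lies in the affine plane, and that the differences of the entries in the second row are units. This defines an open subscheme $Y_3$ of $PGL_3\times U(\Lambda)$, which meets all fibres over $U(\Lambda)$. As the image of $(1:0:0)$ lies in the affine plane, $Y_3$ is open in $\Az^8\times U(\Lambda)$.

For $d>3$ the minors of size $r_d(T)+1$ vanish automatically. Indeed, either there are none, or they involve more than $\rk T$ of the first three rows. Hence $Y$ is open in $Y_3\times\Az^{N(N-3)}$. It meets every geometric fibre, because each new row only has to avoid finitely many proper linear subspaces.
\end{proof}

We now choose the curves that will pass through these points. The numbers $q_j=1+(2n+1-j)\,n!$, $1\le j\le n$, are pairwise coprime, and $N+1<q_n<\cdots<q_1<2q_n$. Put
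$$Q=q_1\cdots q_n,\qquad a_0=0,\qquad a_j=Q/q_j,\qquad H_0=\langle a_1,\ldots,a_n\rangle .$$
Since $a_n<2a_1$, the $N$ smallest elements of $H_0$ are $a_0<a_1<\cdots<a_n$. We give the variable $x_j$ the weight $a_j$. Recall that a numerical semigroup $H$ is symmetric if $H=\{e\mid F-e\notin H\}$ for some $F$, which is then its largest gap.

\begin{lemma}\label{ci}
\begin{enumerate}
\item $H_0$ is symmetric, and its largest gap $F$ exceeds $a_n$.
\item The filtered $A$-algebras with $\gr R\cong A[H_0]$ are exactly those of the form
$$A[x_1,\ldots,x_n]/(G_1,\ldots,G_{n-1}),\qquad G_j=x_j^{q_j}-x_n^{q_n}+h_j,$$
where all terms of $h_j$ have weight less than $Q$.
\item Let $V_0$ be the scheme of all points of $Y$ together with such equations $G_j$, which vanish at $p_1,\ldots,p_N$ and define a smooth curve. Then $V_0\to Y$ is elementary.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By the Chinese remainder theorem each integer is uniquely of the form $\sum e_ja_j$ with $0\le e_j<q_j$ for $j<n$ and $e_n\in\Zz$. Since $q_ja_j=q_na_n$, it lies in $H_0$ if and only if $e_n\ge0$. The claim follows with $F=\sum_{j<n}(q_j-1)a_j-a_n$.

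(2) The same normal form shows that the binomials $x_j^{q_j}-x_n^{q_n}$ define $A[H_0]$. They form a regular sequence, so they generate the ideal of leading forms of $(G_1,\ldots,G_{n-1})$ for any choice of the $h_j$. Conversely, given $R$, lift $t^{a_j}$ to $x_j\in R_{a_j}$. Then $x_j^{q_j}-x_n^{q_n}$ lies in $R_{Q-1}$, which is spanned by monomials of weight less than $Q$. This gives the $h_j$. The resulting map to $R$ is an isomorphism, as it is one on the associated graded rings.

(3) The matrices in $Y$ are invertible. So the conditions $G_j(p_i)=0$ determine the coefficients of $1,x_1,\ldots,x_n$ in $h_j$ and leave the others free. We get an affine space over $Y$, in which $V_0$ is open by Lemma \ref{proj}.

Fix a geometric point of $Y$. Since $q_n>N+1$, we may add to each $G_j$ any polynomial of degree at most $N+1$ that vanishes at the $p_i$. Products of affine linear forms show that we can thereby prescribe the values and differentials of the $G_j$ at any other point $x$, and their differentials at any $p_i$. Being singular at $x$ is thus a condition of codimension $(n-1)+2>\dim\Az^n$ on the equations, and being singular at $p_i$ has codimension $2$. So the general curve is smooth.
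\end{proof}

We can now write down the semigroups. For $T\subset\{1,\ldots,N\}$ let
$$\Delta_T=\{a_{d-1}\mid 1\le d\le N,\ r_d(T)>r_{d-1}(T)\},\qquad E^0_T=H_0\cup(F-\Delta_T).$$
Note that $E^0_T\subset\Nz$, and that $E_T^0$ determines $\Delta_T$ and hence $\rk T$. With odd numbers $b_1,\ldots,b_N$ still to be chosen, put
$$E^i_T=D_{b_i}\big(E^{i-1}_T,E^{i-1}_{T\cup\{i\}}\big)\quad\text{for }T\subset\{i+1,\ldots,N\},\qquad H_i=E^i_\emptyset .$$

\begin{definition}
An \emph{$i$-family} over $S$ is a pointed curve with line bundles $L_{i+1},\ldots,L_N$ such that $L_T=\bigotimes_{j\in T}L_j$ has type $E^i_T$ for every $T\subset\{i+1,\ldots,N\}$, including the empty set.

A class of families is \emph{controlled by $X$} if the following holds.
\begin{enumerate}
\item[(a)] Each family over $S$ determines a morphism $S\to X$, compatibly with isomorphisms and base change.
\item[(b)] There is a family over a scheme $V$ for which $V\to X$ is elementary, and every family over a local ring is isomorphic to a pull-back of it.
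\end{enumerate}
\end{definition}

\begin{lemma}\label{start}
The $0$-families are controlled by $X$.
\end{lemma}
\begin{proof}
Let $(C,P)$ be of type $H_0$ over $A$. After shrinking the base we present $R=\Gamma(\cO_C)$ as in Lemma \ref{ci}(2). Let $p_1,\ldots,p_N$ be disjoint sections of $C\setminus P$. We claim that the bundles $\cO(p_i)$ form a $0$-family if and only if the matrix with columns $(1,x_1(p_i),\ldots,x_n(p_i))$ lies in $Y(A)$.

As $H_0$ is symmetric, $\omega((1-F)P)$ is trivial locally on the base, by Lemma \ref{type}(2) and (3). Let $Z=\sum_{i\in T}p_i$. By Lemma \ref{type}(2) again, $\cO(Z)$ has type $E^0_T$ if and only if $\cO(-Z)$ has type $H_0\setminus\Delta_T$. Evaluation on $Z$ gives exact sequences
$$0\to\coker(R_m\to A^T)\to H^1(\cO(mP-Z))\to H^1(\cO(mP))\to0,$$
which split because the last term is projective. So the condition is that $R_m\to A^T$ has rank $\#\{e\in\Delta_T\mid e\le m\}$ for every $m$. For $m=a_{d-1}$ the module $R_m$ has the basis $1,x_1,\ldots,x_{d-1}$, and the required rank is $r_d(T)$. For $m=a_n$ this means surjectivity, which implies the condition for all larger $m$. The claim follows.

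Now let $(C,P,L_1,\ldots,L_N)$ be any $0$-family. Each $L_i$ has type $H_0\cup\{F\}$. It thus has degree $1$, and $f_*L_i$ is invertible, with local generators that vanish nowhere on $P$. Hence, locally on the base, $L_i\cong\cO(p_i)$ for a unique section $p_i$ of $C\setminus P$. If $p_i$ and $p_j$ met in some fibre, then $L_{T\cup\{i\}}$ and $L_{T\cup\{j\}}$ would have the same type, for all $T$ not containing $i,j$. For $i\neq j$ this contradicts Lemma \ref{sep}. So the sections are disjoint, and locally we obtain a point of $V_0$ from which the family is pulled back.

The first three rows of its matrix are the values of a basis of $R_{a_2}$. Their image in $U(\Lambda)$ does not depend on the basis. Therefore the local morphisms to $X$ glue, which gives (a). The universal curve over $V_0$, with the bundles $\cO(p_i)$, satisfies (b) by the claim and Lemmas \ref{Y} and \ref{ci}(3).
\end{proof}

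\begin{lemma}\label{tower}
If $b_1,\ldots,b_N$ are chosen successively large enough, then the $i$-families are controlled by $X$ for each $i\le N$.
\end{lemma}
\begin{proof}
Assume this for $i-1$, with parameter scheme $V_{i-1}$. Since $X$ is not empty, there is an $(i-1)$-family over some field. It follows that $H_{i-1}$ is a numerical semigroup and that $E^{i-1}_T+H_{i-1}\subset E^{i-1}_T$. Moreover, for $j>i$ the sets
$$H=H_{i-1},\quad E=E^{i-1}_{\{i\}},\quad E_1=E^{i-1}_{\{j\}},\quad E_2=E^{i-1}_{\{i,j\}}$$
satisfy the numerical hypothesis of Lemma \ref{downL}. By \eqref{deg}, it just says that $\deg(L_i\otimes L_j)=\deg L_i+\deg L_j$. Choose $b_i$ so large that Lemmas \ref{cover}(2), \ref{down} and \ref{downL} apply to these sets.

By Lemma \ref{cover}(1), if $(C,P,L_i,\ldots,L_N)$ is an $(i-1)$-family, then every $b_i$-cover of $(C,P,L_i)$, with the bundles $\pi^*L_j$ for $j>i$, is an $i$-family. Conversely, let $(C',P',L'_{i+1},\ldots,L'_N)$ be an $i$-family. Lemma \ref{down} produces $(C,P,L_i)$, and Lemma \ref{downL} produces $L_j$ with $\pi^*L_j\cong L'_j$ for $j>i$. For $T\subset\{i+1,\ldots,N\}$ the bundle $\pi^*L_T$ has type $E^i_T$. By Lemma \ref{cover}(1), $L_T$ and $L_{T\cup\{i\}}$ have the types $E^{i-1}_T$ and $E^{i-1}_{T\cup\{i\}}$. So we have attached an $(i-1)$-family to the given one, and with it a morphism to $X$. This gives (a).

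Let $V_i\to V_{i-1}$ be the scheme of admissible pairs, which is elementary by Lemma \ref{cover}(2). It carries an $i$-family, whose attached $(i-1)$-family is the one pulled back from $V_{i-1}$. An $i$-family over a local ring is given by its attached $(i-1)$-family and an admissible pair, and so comes from $V_i$. This gives (b).
\end{proof}

\begin{theorem}\label{main}
For every non-empty affine scheme $X$ of finite type over $\Zz$ there are a symmetric numerical semigroup $H$ and a smooth surjective morphism
$$\varphi:\cM^H\longrightarrow X$$
with geometrically irreducible fibres, which is onto on $k$-points for every infinite field $k$. In particular, $H$ is the Weierstrass semigroup of a pointed curve over such a field if and only if $X(k)\neq\emptyset$.
\end{theorem}
\begin{proof}
An $N$-family is just a pointed curve of type $H_N$. To get a symmetric semigroup we take one more cover, as in St\"ohr's construction in \cite{To}. Let $F'$ be the largest gap of $H_N$ and put
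$$K=\{e\mid F'-e\notin H_N\}\subset\Nz,\qquad H=D_b(H_N,K),$$
with $b$ large and odd. For each $e$, exactly one of the numbers $2e$ and $2F'+b-2e$ lies in $H$. By Lemma \ref{type}(2) and (3), a line bundle on a curve of type $H_N$ has type $K$ if and only if it is isomorphic to $\omega((1-F')P)$ locally on the base. By Lemmas \ref{cover} and \ref{down}, the curves of type $H$ are therefore, locally on the base, the $b$-covers of the curves of type $H_N$ formed with this bundle. Such covers exist, so $H$ is a semigroup, and it is symmetric. As in Lemma \ref{tower}, the curves of type $H$ are controlled by $X$, the parameter scheme $V$ being the scheme of admissible pairs over $V_N$.

Property (a) now defines $\varphi$. Property (b) gives a morphism $V\to\cM^H$ which is onto on points with values in any local ring, and whose composition with $\varphi$ is elementary. It follows that $\varphi$ is surjective, and onto on $k$-points for infinite $k$. Its geometric fibres are images of those of $V\to X$, hence irreducible.

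For smoothness we use the infinitesimal criterion. Let $A\to A_0$ be a surjection of Artinian local rings, let $\xi_0\in\cM^H(A_0)$, and let $x\in X(A)$ lift $\varphi(\xi_0)$. Then $\xi_0$ comes from a point of $V(A_0)$. Since $V\to X$ is smooth, this point lifts to a point of $V(A)$ above $x$. Its image in $\cM^H(A)$ is the required lift of $\xi_0$.
\end{proof}

\begin{corollary}
\begin{enumerate}
\item Every singularity of finite type over $\Zz$ occurs, up to smooth morphisms, on $\cM^H$ for some symmetric $H$. Over $\Cz$, the stack $\cM^H$ can be non-empty and nowhere reduced, and it can have any positive number of connected components.
\item Let $\Sigma$ be a non-empty set of characteristics. There is a numerical semigroup which is a Weierstrass semigroup over exactly those algebraically closed fields whose characteristic lies in $\Sigma$, if and only if $\Sigma$ is a finite set of primes or the complement of a finite set of primes.
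\item For every number field $k_0$ there is a numerical semigroup which is a Weierstrass semigroup over a field $k$ of characteristic zero if and only if $k_0$ embeds into $k$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Take for $X$ an affine neighbourhood of the singularity, or $\Spec\Zz[\varepsilon]/(\varepsilon^2)$, or a disjoint union of copies of $\Spec\Zz$.

(2) The image of $\cM^H$ in $\Spec\Zz$ is constructible, so the condition is necessary. For the converse take $X=\Spec\Zz/m$ or $X=\Spec\Zz[1/m]$.

(3) Take for $X$ the spectrum of the ring of integers of $k_0$.
\end{proof}

\begin{remark}
A negatively graded deformation of the monomial curve $\Spec\Zz[H]$ is a filtered $A$-algebra $R$ with an isomorphism $\gr R\cong A[H]$. By Lemmas \ref{type} and \ref{proj}, those with smooth fibres form the $\mathbb G_m$-torsor over $\cM^H$ of trivializations of $\cO(P)|_P$. Hence Pinkham's deformation spaces of Gorenstein monomial curves satisfy Murphy's law as well.
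\end{remark}

\end{document}
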